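# A short proof of Shmerkin's pinned distance theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Shmerkin proved that if a planar Borel set has equal Hausdorff and packing dimension $s>1$, then its pinned distance sets have Hausdorff dimension $1$ for all pins outside a set of dimension at most $1$. We prove this in about two pages from textbook facts. The proof uses no entropy, no induction on scales, no good/bad decomposition and no radial projection theorem. It also gives more: the pinned distance sets have positive length, and it suffices that $\dim_P A<2\dim_H A-1$.

## 1. Introduction

For $y\in\mathbb R^2$ let $\Delta_y(x)=|x-y|$. Write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension, and $\mathcal L^1$ for Lebesgue measure on the line.

**Theorem A** (Shmerkin [15]). *Let $A\subset\mathbb R^2$ be a Borel set with $\dim_H A=\dim_P A=s>1$. Then*
$$\dim_H\{y\in\mathbb R^2:\dim_H\Delta_y(A)<1\}\le 1 .$$
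*In particular, $\dim_H\Delta_y(A)=1$ for some $y\in A$.*

We prove the following stronger statement.

**Theorem B.** *Let $A\subset\mathbb R^2$ be a Borel set with $\dim_H A>1$ and $\dim_P A<2\dim_H A-1$. Then*
$$\dim_H\{y\in\mathbb R^2:\mathcal L^1(\Delta_y(A))=0\}\le 1 .$$

Theorem A follows at once. Indeed, $s<2s-1$, sets of positive length have dimension $1$, and a set of dimension at most $1$ cannot contain $A$.

### Previous results and proofs

Shmerkin's proof builds on work of Orponen [13]. It decomposes both energy and entropy along the scales $2^{-(1+\varepsilon)^j}$. It then proves a quantitative radial projection theorem in order to find a pin that is good at all these scales at once. Later work strengthened the result in several directions.

- Keleti and Shmerkin [9] obtained the conclusion of Theorem A when $\dim_H A>1$ and $\dim_P A\le2\dim_H A-1$. They use multiscale entropy, a regularization of measures, an optimization over sequences of scales, and Orponen's radial projection theorem [14].
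- Fiedler and Stull [3] obtained full dimension for many pins in a wider range of dimensions, by a multiscale argument with Kolmogorov complexity. Shmerkin and Wang [16] obtained full dimension of the distance set at the endpoint $\dim_H A=\dim_P A=1$.
- Liu [10] proved that $\dim_H A=\dim_P A>1$ gives positive length for some pin in $A$. He uses Orponen's theorem, a multiscale good/bad decomposition and a multiscale Mizohata–Takeuchi-type estimate. Gan, Liu and Wu [4] extended this by iterated $L^2$ ball inflation, and recovered the threshold $5/4$ of Guth, Iosevich, Ou and Wang [5].
- A recent preprint of OpenAI proves Falconer's conjecture by a much longer multiscale argument; see the accounts [2, 6]. Its statement concerns unpinned distances.

### What is new

The main contribution is the proof. On a square of side $r$, the map $\Delta_y$ is an orthogonal projection plus a constant, up to an error $O(r^2)$. Projection theorems therefore describe the image of the square only at scales between $r^2$ and $r$. The entropy proofs must also control how the images of different squares overlap, and this forces them to chain together many scales.

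We measure smoothness instead of size. We estimate the $L^1$ norm of the distance measure convolved with a mean-zero kernel of width $\delta$. By the triangle inequality, this norm is small as soon as it is small on a typical square, *however the images overlap*. So for each $\delta$ a single partition into squares suffices, and different values of $\delta$ never interact. The directions from the squares to the pins are handled in a few lines, by the same classical estimate that handles the squares.

I do not know a reference for Theorem B itself. It upgrades the Keleti–Shmerkin result above to positive length, apart from the case of equality. It also covers pairs $(\dim_H A,\dim_P A)$, such as $(1.05,1.09)$, that lie outside the range of [4, Theorem 1.1]. That theorem in turn covers pairs which Theorem B does not.

The individual ingredients have precedents. Lemma 1 is the standard Fourier proof of Marstrand's theorem, due to Kaufman [8]. Linearization on small squares is used in [13, 15, 9]. Studying directions through the orthogonal projections of two measures is an idea of Mattila and Orponen [12]. A frequency splitting like that in Step 3 is used for a lower bound in [15, Section 4]. Summing $L^1$ norms of frequency pieces is a familiar route to absolute continuity. It appears in [2, 6], and in [1, 7] for projections of dynamically defined measures.

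### Notation and standard facts

Measures are finite Borel measures with compact support. We write $f\lambda$ for the image of $\lambda$ under $f$, and
$$\widehat\lambda(\xi)=\int e^{-i\xi\cdot x}\,d\lambda(x),\qquad I_a(\lambda)=\iint|x-x'|^{-a}\,d\lambda(x)\,d\lambda(x').$$
For $\theta\in S^1$, let $\pi_\theta(x)=\theta\cdot x$, and let $\theta^\perp$ be $\theta$ rotated by a right angle. Integrals $d\theta$ are with respect to arc length on $S^1$. On the line, put
$$\phi_r=\frac1{2r}\mathbf 1_{[-r,r]},\qquad \psi_\delta=\phi_{\delta/2}-\phi_\delta .$$

Besides basic real analysis, we use only three facts from Mattila's textbook [11].

**(F1)** If $E\subset\mathbb R^2$ is Borel and $0<a<\dim_H E$, then some probability measure $\lambda$ with compact support in $E$ has $I_a(\lambda)<\infty$. (Frostman's lemma, Chapter 8.)

**(F2)** If $\dim_P E<b$, then $E$ is covered by countably many compact sets of upper box dimension less than $b$. (Chapter 5.)

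**(F3)** For $0<a<2$ and a measure $\lambda$ on $\mathbb R^2$, we have $I_a(\lambda)=c_a\int|\widehat\lambda(\xi)|^2|\xi|^{a-2}\,d\xi$ with $c_a>0$. (Lemma 12.12.)

## 2. Kaufman's estimate

**Lemma 1.** *Let $1<a<2$, and let $\lambda$ be a measure on $\mathbb R^2$ with $I_a(\lambda)<\infty$. Then $\pi_\theta\lambda$ has an $L^2$ density for almost every $\theta$, and*
$$\int\|\pi_\theta\lambda\|_2^2\,d\theta<\infty. \tag{1}$$
*Moreover, for $0<r\le\rho$,*
$$\int\|(\phi_r-\phi_\rho)*\pi_\theta\lambda\|_2^2\,d\theta\le C_a\,\rho^{a-1}I_a(\lambda), \tag{2}$$
*where $C_a$ depends only on $a$.*

*Proof.* We have $\widehat{\pi_\theta\lambda}(t)=\widehat\lambda(t\theta)$. So polar coordinates and (F3) give, for $1\le p\le a$,
$$\int_{S^1}\int_{\mathbb R}|t|^{p-1}\,|\widehat{\pi_\theta\lambda}(t)|^2\,dt\,d\theta=\frac{2}{c_p}I_p(\lambda)<\infty .$$
By Plancherel's theorem, the case $p=1$ gives (1). Since $|\widehat{\phi_r}|\le1$ and $|\widehat{\phi_r}(t)-1|\le r|t|$, we have
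$$|\widehat{\phi_r}(t)-\widehat{\phi_\rho}(t)|^2\le4\min(1,\rho|t|)^2\le4(\rho|t|)^{a-1}.$$
Hence the case $p=a$ gives (2). ∎

## 3. Absolute continuity of pinned distance measures

**Proposition 2.** *Let $a,u\in(1,2)$ and $1<b<2a-1$. Let $\mu,\nu$ be probability measures on $\mathbb R^2$ with disjoint compact supports, such that $I_a(\mu)<\infty$ and $I_u(\nu)<\infty$. Suppose that $\operatorname{supp}\mu$ has upper box dimension less than $b$. Then $\Delta_y\mu$ is absolutely continuous for $\nu$-almost every $y$.*

*Proof.* After a dilation, we may assume that the union of the two supports has diameter at most $1$. The constants in $\lesssim$ and $O(\cdot)$ depend only on $\mu,\nu,a,b,u$.

It suffices to find $c>0$ such that
$$D(\delta):=\int\|\psi_\delta*\Delta_y\mu\|_1\,d\nu(y)\lesssim\delta^c\qquad(0<\delta\le1). \tag{3}$$
Indeed, (3) gives $\sum_{k\ge0}\|\psi_{2^{-k}}*\Delta_y\mu\|_1<\infty$ for $\nu$-almost every $y$. For such $y$, the functions $\phi_{2^{-k}}*\Delta_y\mu$ form a Cauchy sequence in $L^1$. They also converge weakly to $\Delta_y\mu$, which therefore has an $L^1$ density.

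Fix $\delta\le r\le\rho\le1$, with $r$ and $\rho$ to be chosen at the end. Let $Q$ range over the half-open grid squares of side $r$ with $\mu(Q)>0$. There are $\lesssim r^{-b}$ of them. Put $\mu_Q=\mu|_Q/\mu(Q)$ and define
$$F(x,\theta)=\|\psi_\delta*\pi_\theta\mu_Q\|_1\qquad(x\in Q).$$
Then $0\le F\le\|\psi_\delta\|_1\le2$. Define also
$$w_r(x,\theta)=\frac{\nu\{y:|\theta^\perp\cdot(x-y)|\le r\}}{2r}=(\phi_r*\pi_{\theta^\perp}\nu)(\pi_{\theta^\perp}x),$$
and likewise $w_\rho$. Thus $w_r$ is the normalized $\nu$-mass of the strip of width $2r$ through $x$ in direction $\theta$.

**Step 1: Linearization.** We claim that
$$D(\delta)\le\iint F\,w_r\,d\theta\,d\mu+O(r^2/\delta). \tag{4}$$

Let $x\in Q\cap\operatorname{supp}\mu$ and $y\in\operatorname{supp}\nu$. Let $J(x,y)\subset S^1$ be the arc of length $2r$ centred at $(x-y)/|x-y|$. For all vectors $v\ne0$ and $h$,
$$0\le|v+h|-|v|-\frac{v}{|v|}\cdot h\le\frac{|h|^2}{2|v|}.$$
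Take $v=x-y$ and $h=z-x$, and recall that the supports are a positive distance apart. For $z\in Q$ and $\theta\in J(x,y)$ we get
$$\Delta_y(z)=\pi_\theta(z)+t_0+O(r^2),$$
where $t_0=|x-y|-\theta\cdot x$ does not depend on $z$.

For any Borel function $f$ we have $\psi_\delta*f\mu_Q=\int\psi_\delta(\cdot-f(z))\,d\mu_Q(z)$. Also,
$$\|\psi_\delta(\cdot-t)-\psi_\delta(\cdot-t')\|_1\le3|t-t'|/\delta .$$
Compare $f=\Delta_y$ with $f=\pi_\theta+t_0$. Since translation by $t_0$ preserves the $L^1$ norm,
$$\|\psi_\delta*\Delta_y\mu_Q\|_1\le F(x,\theta)+O(r^2/\delta).$$
Average this over $\theta\in J(x,y)$, integrate over $x\in Q$ with respect to $\mu$, and sum over $Q$. As $\mu=\sum_Q\mu(Q)\mu_Q$, the triangle inequality gives
$$\|\psi_\delta*\Delta_y\mu\|_1\le\int\frac1{2r}\int_{J(x,y)}F(x,\theta)\,d\theta\,d\mu(x)+O(r^2/\delta).$$
If $\theta\in J(x,y)$, then $|\theta^\perp\cdot(x-y)|\le r|x-y|\le r$. So integrating with respect to $\nu$ and applying Fubini's theorem proves (4).

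**Step 2: $F$ is small on average.** The function $\psi_\delta*\pi_\theta(\mu|_Q)$ is supported in an interval of length $4r$, and there are $\lesssim r^{-b}$ squares. Apply Cauchy–Schwarz jointly in $Q$, $\theta$ and the real variable, and then (2):
$$
\begin{aligned}
\iint F\,d\theta\,d\mu&=\sum_Q\int\|\psi_\delta*\pi_\theta(\mu|_Q)\|_1\,d\theta\\
&\lesssim\Big(r^{1-b}\sum_Q\int\|\psi_\delta*\pi_\theta(\mu|_Q)\|_2^2\,d\theta\Big)^{1/2}\\
&\lesssim\Big(r^{1-b}\,\delta^{a-1}\sum_QI_a(\mu|_Q)\Big)^{1/2}.
\end{aligned}
$$
The squares are disjoint, so $\sum_QI_a(\mu|_Q)\le I_a(\mu)$. Therefore
$$\iint F\,d\theta\,d\mu\lesssim(r^{1-b}\delta^{a-1})^{1/2}. \tag{5}$$

**Step 3: $w_r$ is close to a bounded function.** Clearly $w_\rho\le1/\rho$. Change variables from $\theta^\perp$ to $\theta$ and apply Cauchy–Schwarz. Then use (2) for $\nu$ and (1) for $\mu$:
$$
\begin{aligned}
\iint|w_r-w_\rho|\,d\theta\,d\mu
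&=\int_{S^1}\int_{\mathbb R}|(\phi_r-\phi_\rho)*\pi_\theta\nu|\;d(\pi_\theta\mu)\,d\theta\\
&\le\Big(\int\|(\phi_r-\phi_\rho)*\pi_\theta\nu\|_2^2\,d\theta\Big)^{1/2}\Big(\int\|\pi_\theta\mu\|_2^2\,d\theta\Big)^{1/2}\\
&\lesssim\rho^{(u-1)/2}.
\end{aligned}
\tag{6}
$$

**Conclusion.** Since $0\le F\le2$, we have $Fw_r\le F/\rho+2|w_r-w_\rho|$. So (4), (5) and (6) give
$$D(\delta)\lesssim\frac{r^2}{\delta}+\frac{(r^{1-b}\delta^{a-1})^{1/2}}{\rho}+\rho^{(u-1)/2}.$$
Because $b-1<2(a-1)$, we can fix $\gamma\in(\tfrac12,1)$ such that
$$\kappa:=(a-1)-\gamma(b-1)>0 .$$
Take $r=\delta^\gamma$ and $\rho=\delta^{\kappa/4}$. Since $\kappa<1$, these satisfy $\delta\le r\le\rho\le1$, and
$$D(\delta)\lesssim\delta^{2\gamma-1}+\delta^{\kappa/4}+\delta^{\kappa(u-1)/8}.$$
All three exponents are positive, which proves (3). ∎

## 4. Proof of Theorem B

Choose $a$ and $b$ with $1<a<\dim_H A$ and $\dim_P A<b<2a-1$. By (F1), there is a probability measure $\mu_0$ with compact support in $A$ and $I_a(\mu_0)<\infty$. By (F2), there is a compact set $K\subset\operatorname{supp}\mu_0$ with $\mu_0(K)>0$ and upper box dimension less than $b$. Since $K\subset A$, it suffices to show that
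$$Z=\{y:\mathcal L^1(\Delta_y(K))=0\}$$
has Hausdorff dimension at most $1$.

The set $\Delta_{y'}(K)$ lies in the closed $|y-y'|$-neighbourhood of the compact set $\Delta_y(K)$. Hence $y\mapsto\mathcal L^1(\Delta_y(K))$ is upper semicontinuous, and $Z$ is Borel.

Suppose that $\dim_H Z>1$. By (F1), there are $u\in(1,2)$ and a probability measure $\nu_0$ with compact support in $Z$ and $I_u(\nu_0)<\infty$. As $\nu_0$ has no atoms, we can choose distinct points $x_0\in\operatorname{supp}(\mu_0|_K)$ and $y_0\in\operatorname{supp}\nu_0$. Let $\mu$ and $\nu$ be the normalized restrictions of $\mu_0|_K$ and $\nu_0$ to disjoint closed discs centred at $x_0$ and $y_0$.

Proposition 2 applies to $\mu$ and $\nu$. It gives a point $y\in Z$ for which the probability measure $\Delta_y\mu$ is absolutely continuous. But this measure is carried by the null set $\Delta_y(K)$, a contradiction. This proves Theorem B, and hence Theorem A. ∎
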